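\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{para}[theorem]{}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Pic}{Pic}
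\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Nrd}{Nrd}

\begin{document}

\title{The least supersingular prime of an elliptic curve and small heights in division fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/\bQ$ be an elliptic curve of naive height $H$. We prove that $E$ has good supersingular reduction at a prime $p$ with $\log\log p\ll(\log\log H)^6$. The bound previously known for all curves was $\log\log p\ll\log H$. More generally, given $j\in\bQ$ and any $k$ primes, we find a supersingular prime of $j$ outside the given set whose logarithm is polynomial in the logarithmic height of $j$ and quasi-polynomial in $k$. The proofs are unconditional and effective. As an application, we improve the known lower bound for the height on the field $\bQ(E_{\mathrm{tor}})$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Supersingular primes}
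A theorem of Elkies \cite{Elk} says that an elliptic curve over $\bQ$ has infinitely many primes of supersingular reduction. As with Dirichlet's theorem, one can ask for a statement in the style of Linnik: how large can the first such prime be? Write the curve as $E: y^2=x^3+a_4x+a_6$ with $a_4,a_6\in\bZ$, and put $H=\max(|a_4|^3,a_6^2,20)$.

Elkies's argument is effective, and Frey \cite{Fre} worked out what it gives. Combined with Linnik's theorem, it produces a supersingular prime $p$ with $\log p$ bounded by a power of the conductor, so that $p\le\exp(H^{O(1)})$. The reason for this size is that the argument needs an auxiliary prime with a prescribed quadratic character at each of the $k$ primes that must be avoided. Such primes have density about $2^{-k}$, and $k$ can be as large as a constant times $\log H/\log\log H$. The Riemann hypothesis does not remove this loss. Our first result does.

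\begin{theorem}\label{thm_least}
There is an absolute, effectively computable constant $C$ with the following property. For every $E/\bQ$ as above and every integer $n\geq1$, there is a prime $p>n$ of good supersingular reduction for $E$ with
\[\log\log p\le C\big(\log(n+\log H)\big)^6 .\]
\end{theorem}

We deduce this from a statement about $j$-invariants. Call $p$ \emph{supersingular for} $j\in\bQ$ if $j$ is $p$-integral and $j \bmod p$ is a supersingular invariant. Let $h$ denote the absolute logarithmic Weil height, and put $\eta=3+\log\max(1,|j|)$.

\begin{theorem}\label{thm_avoid}
There is an absolute, effectively computable constant $C$ with the following property. For every $j\in\bQ$ and every set $S$ of $k$ primes, there is a prime $p\notin S$ which is supersingular for $j$ and satisfies
\[\log p\le (1+h(j))\cdot\eta\cdot\exp\Big(C\big(\log(k+2+\log\eta)\big)^6\Big).\]
\end{theorem}

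The bound does not involve the sizes of the primes in $S$. The new feature is the dependence on $k$: for bounded $k$, a bound of this shape can be read off from \cite{Elk}.

These theorems are surely far from the truth. The heuristics of Lang and Trotter \cite{LT} suggest that the least supersingular prime is at most a power of $\log H$. We do not prove this, and we obtain a bound polynomial in $H$ only when $|j|$ and the number of primes of additive reduction are bounded.

\subsection{Small heights}
Let $\bQ(E_{\mathrm{tor}})$ be the field generated by the torsion points of $E$. Habegger \cite{Hab} proved that the height is bounded away from zero on its nonzero elements that are not roots of unity. His proof uses one sufficiently large supersingular prime, and Frey \cite{Fre} made the dependence on that prime explicit. The resulting lower bound has the form $\exp(-\exp((\log H)^{O(1)}))$ or worse. Theorem \ref{thm_least} replaces $\log H$ by $\log\log H$.

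\begin{theorem}\label{thm_height}
Suppose that $E/\bQ$ does not have complex multiplication. Then every nonzero $\alpha\in\bQ(E_{\mathrm{tor}})$ which is not a root of unity satisfies
\[h(\alpha)\geq\exp\Big(-\exp\big(C(\log\log H)^6\big)\Big),\]
where $C$ is an absolute constant.
\end{theorem}

\subsection{Outline of the proof of Theorem \ref{thm_avoid}}
For suitable $D$, let $P_D$ be the product of the Hilbert class polynomials of discriminants $-D$ and $-4D$. The Hilbert symbols $(P_D(j),-D)_v$ have product $1$, and they are trivial except at the real place and at supersingular primes. So it suffices to find a small $D$ for which the product of the symbols over $S\cup\{\infty\}$ is $-1$. We proceed in three steps.
\begin{enumerate}
\item For a supersingular prime $p\in S$, we express the symbol at $p$ as a sum over the ideals of norm $D$ in $\bQ(\sqrt{-p})$. Apart from a sparse set of $D$, each summand depends only on a ring class of controlled conductor.
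\item The symbol at $p$ is trivial as soon as \emph{one} prime factor of $D$ is inert in $\bQ(\sqrt{-p})$. Hence $O(\log k)$ well-chosen factors can do the work of $k$ congruence conditions.
\item We arrange that exactly one place in $S\cup\{\infty\}$ has symbol $-1$.
\end{enumerate}

\subsection{Contributions from the excluded primes}
The last step is the main difficulty. Elkies takes the distinguished place to be $\infty$, with $D$ prime. But if $j$ is extremely close to $1728$, then $P_D(j)>0$ for all composite $D$ of moderate size, so the second step destroys the real contribution along with the others.

We therefore make use of the primes that we are trying to avoid. Either they are all harmless for most prime values of $D$, and we use the real place, or one of them, $p_0$, is not. In the second case we take $D=q_1\cdots q_s\ell$, where $s$ is a power of $2$ and the $q_i$ all lie in a single ring class $g$ of $\bQ(\sqrt{-p_0})$. The sum at $p_0$ has $2^s$ terms, but the congruence $(g+g^{-1})^s\equiv g^s+g^{-s}\pmod 2$ collapses it to two. Enough freedom remains in the choice of the $q_i$ to silence the other primes of $S$.

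\subsection{Previous work}
The reciprocity argument and the polynomials $P_\ell$, for $\ell$ prime, are due to Elkies \cite{Elk}. Fouvry and Murty \cite{FM} iterated his construction to count supersingular primes of a fixed curve. The closest earlier result is Frey's bound \cite[\S2]{Fre}. Sahu \cite{Sah} and Mello \cite{Mel} give further height bounds whose input is a single supersingular prime.

Our local analysis rests on the work of Gross \cite{Gro} and Gross--Zagier \cite{GZ}. The binary lattice orthogonal to Frobenius appears in Kaneko's work \cite{Kan}, and the genus condition in Lemma \ref{lem_genus} is known; compare \cite{CX}. Splitting a local intersection number into a term of bounded depth and a deep term, and estimating the latter on average by counting points in nested lattices, is a technique of \cite{SSTT,MST}.

\subsection{Organization of paper}
In \S\ref{sec_rec} we set up the reciprocity law. In \S\ref{sec_local} we compute the local term at a supersingular prime, and in \S\ref{sec_aux} we construct the primes $q_i$. We prove Theorem \ref{thm_avoid} in \S\ref{sec_pf} and deduce the other two theorems in \S\ref{sec_app}.

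\subsection*{Notation} All implied constants are absolute and effectively computable. We write $v_p$ for the valuation on $\overline{\bQ}_p$ with $v_p(p)=1$, and $J(\tau)$ for the modular invariant. The number $j\in\bQ$ is fixed until \S\ref{sec_app}.

\section{Class polynomials and reciprocity}\label{sec_rec}

\begin{para}\label{par_adm}
We call an integer $D>7$ \emph{admissible} if it is squarefree, prime to $3$, and congruent to $7$ modulo $8$. For such $D$ put $K=\bQ(\sqrt{-D})$ and $P_D=\cH_{-D}\cH_{-4D}$, where $\cH_\Delta\in\bZ[X]$ is the Hilbert class polynomial of discriminant $\Delta$. The two factors are monic and irreducible, of the same degree, which is at least $2$. Thus $P_D$ has even degree and $P_D(j)\neq0$.

We use the following standard facts; see \cite{Cox}. The roots of $P_D$ lie in the ring class field $\Omega$ of discriminant $-4D$. This field is generalized dihedral over $\bQ$, is unramified over $K$ at odd primes, and contains $\sqrt{q^*}$ for every prime $q\mid D$, where $q^*=\leg{-1}{q}q$. If an odd prime $p$ is inert in $K$, then the roots of $P_D$ lie in the unramified quadratic extension of $\bQ_p$. By Deuring's theorem, if $p$ is not split in $K$, then they reduce to supersingular invariants.
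\end{para}

\begin{defn}
Let $D$ be admissible. Define $\delta_\infty(D)\in\bZ/2$ to be $1$ if $P_D(j)<0$, and $0$ otherwise. For an odd prime $p\nmid D$, define $\delta_p(D)=v_p(P_D(j))\bmod 2$ if $p$ is inert in $K$, and $\delta_p(D)=0$ if $p$ is split.
\end{defn}

At these places $(P_D(j),-D)_v=(-1)^{\delta_v(D)}$. Note that
\begin{equation}\label{eq_notss}
\delta_p(D)=0\quad\text{unless $p$ is supersingular for $j$.}
\end{equation}
Indeed, let $p$ be inert. If $v_p(j)<0$, then $v_p(P_D(j))=v_p(j)\deg P_D$ is even. If $j$ is $p$-integral with ordinary reduction, then $P_D(j)$ is a $p$-adic unit.

\begin{lemma}\label{lem_ram}
Let $D$ be admissible, and let $q\mid D$ be a prime which is not supersingular for $j$. Then $P_D(j)$ is a square in $\bQ_q$.
\end{lemma}
\begin{proof}
If $v_q(j)<0$, then $P_D(j)\in j^{\deg P_D}(1+q\bZ_q)$ is a square. Otherwise $P_D(j)$ is a unit, and it suffices to show that $P_D\bmod q$ is a square.

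Fix an embedding $\Omega\subset\overline{\bQ}_q$. The inertia group of $\Omega$ has order $2$, so the roots that it does not fix come in pairs with equal reductions. Let $z$ be a fixed root, and let $A$ be an elliptic curve over $\bQ_q^{\mathrm{ur}}$ with invariant $z$. By \cite[Theorem 2]{ST}, inertia acts on the $2$-adic Tate module of $A$ through the automorphism group of the potential good reduction $\bar A$. It acts nontrivially on the geometric endomorphism algebra $K$ of $A$, since $q$ ramifies in $K$. Hence $\Aut(\bar A)/\{\pm1\}$ has even order. As $q\geq5$, this forces $z\equiv1728$.

So every root of $P_D\bmod q$ other than $1728$ has even multiplicity. The degree is even, so the same holds for $1728$. As $P_D$ is monic, its reduction is a square in $\bF_q[X]$.
\end{proof}

\begin{lemma}\label{lem_real}
Let $D=D_0\ell$ be admissible, where $\ell$ is a prime with $\ell>\eta^2D_0$. Then $\delta_\infty(D)=1$ if $D_0=1$, and $\delta_\infty(D)=0$ otherwise.
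\end{lemma}
\begin{proof}
Let $s$ be the number of prime factors of $D_0$. By genus theory, each of $\cH_{-D}$ and $\cH_{-4D}$ has exactly $2^s$ real roots. For $a\mid D_0$ put $t_a=\sqrt D/a$, so that $t_a>\eta\geq3$. The forms $(a,0,D/a)$ and $(a,-a,(a+D/a)/4)$ give the roots $J(it_a)$ of $\cH_{-4D}$ and $J((1+it_a)/2)$ of $\cH_{-D}$. These are distinct, so they are all the real roots.

The $q$-expansion gives $|J(\tau)-e^{-2\pi i\tau}|\le800$ for $\operatorname{Im}\tau\geq3/2$. Hence $J(it_a)>|j|$ and $J((1+it_a)/2)<-|j|$. The sign of $P_D(j)$ is therefore $(-1)^{2^s}$.
\end{proof}

\begin{lemma}\label{lem_genus}
Let $D$ be admissible, and let $p\nmid D$ be an odd prime. If $\leg{-p}{q}=-1$ for some prime $q\mid D$, then $\delta_p(D)=0$.
\end{lemma}
\begin{proof}
We may assume that $p$ is inert in $K$. The roots of $P_D$ outside $\bQ_p$ come in conjugate pairs, which make an even contribution to $v_p(P_D(j))$. Suppose that some root $z$ lies in $\bQ_p$. Each factor of $P_D$ has a real root, so the stabilizer of $z$ in $\mathrm{Gal}(\Omega/\bQ)$ is generated by a conjugate of complex conjugation. Frobenius at $p$ fixes $z$ and is nontrivial, so it is this generator. Its action on $\sqrt{q^*}$ gives $\leg{q^*}{p}=\leg{-1}{q}$. By quadratic reciprocity $\leg{-p}{q}=1$, a contradiction.
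\end{proof}

\begin{proposition}\label{prop_rec}
Let $S$ be a finite set of primes containing $2$, and let $D$ be admissible with no prime factor in $S$. Suppose that
\begin{equation}\label{eq_goal}
\delta_\infty(D)+\sum_{p\in S\setminus\{2\}}\delta_p(D)=1 .
\end{equation}
Then there is a prime $p\notin S$, supersingular for $j$, with $\log p\ll(1+h(j))\sqrt D(\log D)^2$.
\end{proposition}
\begin{proof}
The symbol $(P_D(j),-D)_2$ is trivial, because $-D\equiv1\pmod 8$. By \eqref{eq_goal} and Hilbert reciprocity, $(P_D(j),-D)_p=-1$ for some prime $p\notin S$. By \eqref{eq_notss} and Lemma \ref{lem_ram}, this prime is supersingular for $j$. It divides $D$ or the numerator of $P_D(j)$.

The logarithm of the absolute value of that numerator is at most $h(j)\deg P_D+\sum_z\log(1+|z|)$, where $z$ runs over the roots. We have $\deg P_D\ll\sqrt D\log D$. A reduced form with first coefficient $a$ gives a root with $\log(1+|z|)\ll\sqrt D/a$, and the number of such forms is $O(\sum_{d\mid a}1)$. So the sum over $z$ is $O(\sqrt D(\log D)^2)$.
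\end{proof}

\section{The local term at a supersingular prime}\label{sec_local}

In this section $p\geq5$ is a prime which is supersingular for $j$. We put $F=\bQ(\sqrt{-p})$ and $W=W(\overline{\bF}_p)$.

\subsection*{Canonical lifts}
\begin{para}\label{par_gross}
Fix an elliptic curve over $\bF_p$ with invariant $j\bmod p$. Let $\bar E$ be its base change to $\overline{\bF}_p$, let $\cO=\End(\bar E)$, and let $\pi_0\in\cO$ be the Frobenius. The group $\cO^\times/\{\pm1\}$ has order at most $3$, and the elements of $\cO$ of reduced norm $p$ are those of $\cO^\times\pi_0$. Write $\cO_p=\cO\otimes\bZ_p$.

Let $u\in\cO$ have trace zero and reduced norm prime to $p$. Then $\bZ_p[u]$ is the unramified quadratic extension of $\bZ_p$. We use three results from \cite[\S\S2--3]{Gro} and \cite[Proposition 2.3]{GZ}, together with the Serre--Tate theorem.
\begin{enumerate}
\item In the deformation space of $\bar E$, the closed formal subscheme over which $u$ lifts is a section over $W$. We denote the corresponding curve by $E_u/W$, and its invariant by $z_u$.
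\item For $n\geq1$ we have $\End(E_u\bmod p^n)=\cO\cap(\bZ_p[u]+p^{n-1}\cO_p)$.
\item We have $v_p(z_u-z_{u'})=\frac12\sum_{n\geq1}\#\Isom(E_u\bmod p^n,E_{u'}\bmod p^n)$.
\end{enumerate}
We put $f(u)=v_p(j-z_u)\in\bZ_{>0}\cup\{\infty\}$. This is unchanged if $u$ is negated or conjugated by $\cO^\times$.
\end{para}

\subsection*{Vectors and ideals}
\begin{para}\label{par_ideal}
Let $\pi\in\cO$ satisfy $\pi^2=-p$, and identify $F$ with $\bQ(\pi)$ by $\sqrt{-p}\mapsto\pi$. The units of $F$ are $\pm1$, so $\cO^\times/\{\pm1\}$ acts freely by conjugation on the set of such $\pi$. There are at most $\#\cO^\times$ of them, so they form at most two conjugacy classes.

Let $\Lambda_\pi=\{u\in\cO: u\pi=-\pi u\}$, the orthogonal complement of $\bZ[\pi]$ in $\cO$. It is a lattice in a one-dimensional left $F$-vector space. It is invertible over its ring of multipliers $R_\pi$, which contains $\bZ[\sqrt{-p}]$. The form $\Nrd$ on $\Lambda_\pi$ is a positive integer multiple of a primitive form of discriminant $-p$ or $-4p$. At a prime $q\nmid2p$, both $\cO$ and $\bZ[\pi]$ are unimodular, and hence so is $\Lambda_\pi$.

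Suppose that $u\in\Lambda_\pi$ has norm prime to $2p$. Then the form $\Nrd$ on $\Lambda_\pi$ is primitive, and $R_\pi u=\fa\Lambda_\pi$ for a unique ideal $\fa\subset R_\pi$, which has norm $\Nrd(u)$. We identify the ideals of odd norm in $R_\pi$ with those in $\cO_F$, and we say that the pair $(\pi,\pm u)$ is \emph{attached} to $\fa$.

Given $\pi$ and $\fa$, there is at most one such $\pm u$. Conjugation by $\cO^\times$ does not change $\fa$, while $(-\pi,\pm u)$ is attached to $\bar\fa$. The class of $\fa$ in $\Cl(F)$ is determined by the conjugacy class of $\pi$. In particular:
\begin{equation}\label{eq_support}
\text{the ideals with an attached pair lie in at most two classes of }\Cl(F).
\end{equation}
\end{para}

\begin{defn}
For an ideal $\fa\subset\cO_F$ prime to $2p$, let $\varphi(\fa)=\sum f(u)$, where the sum is over the $\cO^\times$-conjugacy classes of pairs $(\pi,\pm u)$ attached to $\fa$. For $n\geq1$, we call $\fa$ \emph{$n$-shallow} if $f(u)<n$ for all of these pairs. An ideal with no attached pair is $n$-shallow and has $\varphi(\fa)=0$.
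\end{defn}

\begin{proposition}\label{prop_local}
Let $D$ be admissible, and suppose that $p$ is inert in $K$. Then
\[\delta_p(D)\equiv\sum_{\{\fa,\bar\fa\}}\varphi(\fa)\pmod 2,\]
where the sum contains one ideal from each conjugate pair of ideals of norm $D$ in $\cO_F$.
\end{proposition}
\begin{proof}
As in Lemma \ref{lem_genus}, $\delta_p(D)$ is the parity of $\sum v_p(j-z)$, taken over the roots $z\in\bZ_p$ of $P_D$ with $z\equiv j\pmod p$.

By \S\ref{par_gross}(1), the roots of $P_D$ in $W$ congruent to $j$ are exactly the $z_u$ with $u\in\cO$ and $u^2=-D$. Two such roots $z_u,z_{u'}$ are equal if and only if $E_u\cong E_{u'}$, that is, if and only if $u'=\pm\gamma u\gamma^{-1}$ for some $\gamma\in\cO^\times$. The Frobenius automorphism of $W$ sends $z_u$ to $z_{\pi_0u\pi_0^{-1}}$. So $z_u\in\bZ_p$ if and only if $\pi u\pi^{-1}=\pm u$ for some $\pi\in\cO$ of norm $p$.

The plus sign cannot occur, since $p$ is not a norm from $K=\bQ(u)$. Therefore $z_u\in\bZ_p$ if and only if $u\in\Lambda_\pi$ for some $\pi$ with $\pi^2=-p$. This $\pi$ is unique up to sign, because the ratio of two choices is a unit of $K$.

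Thus each root under consideration comes from exactly the conjugacy classes of $(\pi,\pm u)$ and $(-\pi,\pm u)$. These are attached to conjugate ideals of norm $D$, which are distinct because $D$ is squarefree and prime to $2p$. Each root is therefore counted exactly once in the stated sum.
\end{proof}

\subsection*{Shallow and deep ideals}
Let $G_n=\Pic(\bZ+8p^n\cO_F)$. Two ideals prime to $2p$ have the same class in $G_n$ if their ratio is generated by an element congruent modulo $8p^n$ to a rational integer prime to $2p$. In that case their norms agree modulo $8$. The class of $\bar\fa$ is the inverse of the class of $\fa$.

\begin{lemma}\label{lem_class}
If $\fa$ is $n$-shallow and $\fa'$ has the same class in $G_n$, then $\fa'$ is $n$-shallow and $\varphi(\fa')=\varphi(\fa)$.
\end{lemma}
\begin{proof}
Write $\fa'=\alpha\fa$ with $\alpha$ as above. Then $\alpha$ is a unit of $R_\pi$ locally at $2$ and at $p$, so $(\pi,\pm u)$ is attached to $\fa$ if and only if $(\pi,\pm\alpha u)$ is attached to $\fa'$. We have $\alpha u\in\bZ_pu+p^n\cO_p$. By \S\ref{par_gross}(2), $\alpha u$ lifts to $E_u\bmod p^n$. By \S\ref{par_gross}(1), it follows that $z_{\alpha u}\equiv z_u\pmod{p^n}$. Since $f(u)<n$, we get $f(\alpha u)=f(u)$.
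\end{proof}

\begin{lemma}\label{lem_sparse}
Let $D_0$ be a product of $s\geq0$ distinct primes not dividing $2p$. Let $L\geq1$ and $m\geq1$. Among the primes $\ell\le L$ with $\ell\nmid2pD_0$:
\begin{enumerate}
\item the number for which some ideal of norm $D_0\ell$ has an attached pair is $O(2^s(1+L/\sqrt p))$;
\item the number for which some ideal of norm $D_0\ell$ is not $3m$-shallow is $O(2^s(1+L/p^{m-1}))$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may fix $\pi$. A vector attached to an ideal of norm $D_0\ell$ lies in $\fd\Lambda_\pi$, for one of the at most $2^s$ ideals $\fd$ of norm $D_0$. Different primes $\ell$ give vectors on different lines. In a plane lattice of covolume $V$, the nonzero vectors of squared length at most $X$ lie on $O(1+X/V)$ lines. Applying this to $\fd\Lambda_\pi$, with $V\gg D_0\sqrt p$ and $X=D_0L$, gives (1).

For (2), suppose that $f(u_0)\geq3m$ and $f(u)\geq3m$. Then $v_p(z_u-z_{u_0})\geq3m$. Each $n$ contributes at most $3$ to the right side of \S\ref{par_gross}(3), so $E_u\cong E_{u_0}$ modulo $p^m$. By \S\ref{par_gross}(2), and since $u$ has trace zero, we get
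\[u\in\bZ_p\gamma u_0\gamma^{-1}+p^{m-1}\cO_p\quad\text{for some }\gamma\in\cO^\times .\]
The group $\Lambda_\pi/p^{m-1}\Lambda_\pi\cong(\bZ/p^{m-1})^2$ injects into $\cO/p^{m-1}\cO$. For each $\gamma$, the displayed condition confines $u$ to a cyclic subgroup of it. So the vectors with $f(u)\geq3m$ lie in at most three sublattices of $\Lambda_\pi$, each of index a power of $p$ that is at least $p^{m-1}$. Their intersections with $\fd\Lambda_\pi$ have covolume $\gg D_0p^{m-1}$, and we conclude as before.
\end{proof}

\section{Auxiliary primes in a ring class}\label{sec_aux}

We need Linnik's theorem in the following form.

\begin{theorem}[Linnik, Weiss \cite{Wei}; see {\cite[Theorem 3.1]{TZ}}]\label{thm_Linnik}
There is an absolute effective constant $c\geq1$ with the following property. Let $F$ be $\bQ$ or an imaginary quadratic field, with discriminant $d_F$. Let $m\geq2$ be an integer, let $X\geq m|d_F|$, and let $L\geq X^c$. Then every narrow ray class modulo $m$ contains at least $L/(X^c\log L)$ prime ideals whose norm is a prime number at most $L$.
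\end{theorem}

The constant $c$ keeps this meaning from now on.

\begin{proposition}\label{prop_kill}
Let $N$ be sufficiently large, let $Y\geq N$, and let $s$ be an integer with $4\log N+2\le s\le N$. Let $S$ be a set of at most $N$ primes, containing $2$ and a prime $p_0$ with $5\le p_0\le Y$. Let $F=\bQ(\sqrt{-p_0})$, and let $g\in\Pic(\bZ+8p_0^n\cO_F)$, where $p_0^n\le Y^9$. Then there are distinct primes $q_1,\dots,q_s\notin S$ such that:
\begin{enumerate}
\item each $q_i$ is the norm of a prime ideal in the class $g$, and $\log q_i\ll(\log Y)^2$;
\item for every $p\in S\setminus\{2,p_0\}$ with $p\le Y$, there is an $i$ with $\leg{-p}{q_i}=-1$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $r=\lceil100c\log Y\rceil$ and $Q=Y^{2r}$. Let $\cQ$ be the set of primes $q\le Q$ outside $S$ that are norms of prime ideals in the class $g$. We have $8p_0^n|d_F|\le Y^{11}$, so Theorem \ref{thm_Linnik} gives
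\[\#\cQ\geq\frac{Q}{4Y^{11c}\log Q}.\]
For $p$ as in (2), let $\chi_p$ be the quadratic character of $\bQ(\sqrt{-p})$. Call $p$ \emph{resistant} if $\chi_p(q)=-1$ for fewer than a quarter of the $q\in\cQ$.

We claim that there are fewer than $r$ resistant primes. Suppose that $B$ is a set of $r$ of them, and put
\[w(a)=\prod_{p\in B}\Big(1+\tfrac12\chi_p(a)\Big)>0 .\]
Every nonempty product of these characters is a nonprincipal character of modulus at most $4Y^r$. Expanding $w$ therefore gives $\sum_{a\le Q}w(a)\le Q+4(2Y)^r\le2Q$. On the other hand, the mean of $\log w$ over $\cQ$ is at least
\[r\Big(\tfrac34\log\tfrac32+\tfrac14\log\tfrac12\Big)\geq0.13\,r\geq13c\log Y .\]
By the inequality of arithmetic and geometric means,
\[Y^{13c}\le\frac{2Q}{\#\cQ}\le16\,Y^{11c}\,r\log Y,\]
which is false for large $Y$. This proves the claim.

We deal with all resistant primes at once. For each of them, $F(\sqrt{-p})/F$ is ramified above $p$, whereas the ring class field of conductor $8p_0^n$ and the other such quadratic extensions are not. So these extensions of $F$ are linearly disjoint. Hence there is a ray class modulo $8p_0^n\prod p$, the product being over the resistant primes, whose prime ideals lie in $g$ and are inert in every $F(\sqrt{-p})$. Apply Theorem \ref{thm_Linnik} with $X=Y^{r+11}$ and $L=X^{2c}$. We obtain a prime $q_1\notin S$ which satisfies (1) and has $\chi_p(q_1)=-1$ for all resistant $p$.

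We choose the remaining primes from $\cQ$, one at a time. Suppose that some primes $p$ still fail (2). None of them is resistant, so by averaging there is a $q\in\cQ$ with $\chi_p(q)=-1$ for at least a quarter of them. Such a $q$ has not been chosen before. Since $(3/4)^{s-1}N<1$, condition (2) holds after at most $s-1$ steps. If fewer steps were needed, we complete the list with unused elements of $\cQ$.
\end{proof}

\section{Proof of Theorem \ref{thm_avoid}}\label{sec_pf}

\subsection*{The parameters}
\begin{para}\label{par_param}
We add $2$ and $3$ to $S$. Let $N$ be the maximum of $k+2+\log\eta$ and a sufficiently large absolute constant, so that $\#S\le N$. Let $s$ be the least power of $2$ with $s\geq4\log N+2$. Then $s\ll\log N$ and $2^s\ll N^6$.

Let $S'$ be the set of primes $p\geq5$ in $S$ that are supersingular for $j$. By \eqref{eq_notss}, only $3$ and the primes of $S'$ can contribute to the sum in \eqref{eq_goal}.

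Call $p\in S'$ \emph{small} if the class number of $\bQ(\sqrt{-p})$ is at most $4s$. By Tatuzawa's theorem \cite{Tat}, this class number is $\gg p^{2/5}$, with an effective constant, for all primes $p$ with at most one exception $p^*$. Let $M_0$ be $24$ times the product of the small primes other than $p^*$, so that $\log M_0\ll s^{5/2}$. Put $M=M_0p^*$ if $p^*$ exists, is small, and is at most $(M_0N)^{2c+10}$. Otherwise put $M=M_0$. Finally, set
\[Z=(MN)^{2c+10},\qquad Y=Z^{24c+4}.\]
In both cases, every small prime $p\le Z$ divides $M$, and $\log Y\ll s^{5/2}$.
\end{para}

\begin{defn}
Let $p\in S'$ with $p\le Z$. Let $m(p)$ be the least integer with $p^{m(p)-1}\geq Z$, and put $n(p)=3m(p)$, so that $p^{n(p)}\le Z^9$. We call $p$ \emph{active} if $p\nmid M$ and, in the notation of \S\ref{sec_local} for this prime, there is an $n(p)$-shallow ideal $\fa$ of norm congruent to $7$ modulo $8$ such that $\varphi(\fa)$ is odd.
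\end{defn}

In each of the two cases below, we construct an admissible $D$, with no prime factor in $S$, which satisfies \eqref{eq_goal} and
\begin{equation}\label{eq_size}
D\le\eta^2\exp(O(s^6)).
\end{equation}

\subsection*{Case 1: no prime is active}
Put $L=\eta^2Z$, and note that $\log L\ll N$. By Theorem \ref{thm_Linnik}, there are $\gg L/(M^cN)$ primes $\ell\le L$ with $\ell\equiv-1\pmod M$. We discard $\ell$ in each of the following situations:
\begin{enumerate}
\item $\ell\in S$ or $\ell\le\eta^2$;
\item for some $p\in S'$ with $p>Z$, an ideal of norm $\ell$ in $\bQ(\sqrt{-p})$ has an attached pair;
\item for some $p\in S'$ with $p\le Z$, an ideal of norm $\ell$ in $\bQ(\sqrt{-p})$ is not $n(p)$-shallow.
\end{enumerate}
By Lemma \ref{lem_sparse} with $D_0=1$, the number of primes discarded is
\[\ll NL/\sqrt Z=L/(M^{c+5}N^{c+4}).\]
As $N$ is large, some $\ell$ remains. We take $D=\ell$. It is admissible because $24\mid M$, and it satisfies \eqref{eq_size}.

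By Lemma \ref{lem_real}, $\delta_\infty(D)=1$. Every odd prime dividing $M$ splits in $\bQ(\sqrt{-\ell})$ and contributes nothing. Let $p\in S'$ be inert in this field. If $p>Z$, then $\delta_p(D)=0$ by (2) and Proposition \ref{prop_local}. If $p\le Z$, then the ideals of norm $\ell$ are $n(p)$-shallow by (3). Since $p\nmid M$ and $p$ is not active, $\varphi$ is even on them, and again $\delta_p(D)=0$. This proves \eqref{eq_goal}.

\subsection*{Case 2: there is an active prime $p_0$}
We use the notation $F$, $\varphi$, $G_n$ of \S\ref{sec_local} for the prime $p_0$, and we write $n=n(p_0)$. By Lemma \ref{lem_class}, there is a class $x\in G_n$, of norm $7$ modulo $8$, such that $\varphi$ is odd on every ideal in $x$. Let $m'$ be the least integer with $p_0^{m'-1}\geq Y$, and put $n'=3m'$. Then $n'\geq n$ and $p_0^{n'}\le Y^9$.

\medskip\noindent\emph{The class $g$.}
Since $p_0\le Z$ and $p_0\nmid M$, the prime $p_0$ is not small. So $\#\Cl(F)>4s$. By genus theory the $2$-Sylow subgroup of $\Cl(F)$ is cyclic. As $2s$ is a power of $2$, the $2s$-th powers form a subgroup of order at least $\#\Cl(F)/2s>2$. The map $G_{n'}\to\Cl(F)$ is surjective. By \eqref{eq_support}, we can therefore choose $g\in G_{n'}$ such that
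\begin{equation}\label{eq_miss}
\varphi \text{ vanishes on all ideals whose class in $\Cl(F)$ is the image of } xg^{-2s}.
\end{equation}
Let $q_1,\dots,q_s$ be the primes given by Proposition \ref{prop_kill} for this $g$, and let $\fq_i$ be a prime ideal of norm $q_i$ in the class $g$. Put $D_0=q_1\cdots q_s$. Then
\[\log D_0\ll s(\log Y)^2\ll s^6 .\]
The $q_i$ are congruent to one another modulo $8$, and $s$ is even, so $D_0\equiv1\pmod 8$.

\medskip\noindent\emph{The prime $\ell$.}
Put $L=\eta^2D_0Y$, so that again $\log L\ll N$. We have $8p_0^n|d_F|\le Z^{11}$. By Theorem \ref{thm_Linnik}, there are $\gg L/(Z^{11c}N)$ primes $\ell\le L$ that are norms of a prime ideal $\fl$ whose class in $G_n$ is $xg^{-s}$. We discard $\ell$ in each of the following situations:
\begin{enumerate}
\item $\ell\in S$ or $\ell\le\eta^2D_0$;
\item for some $p\in S'$ with $p>Y$, an ideal of norm $D_0\ell$ in $\bQ(\sqrt{-p})$ has an attached pair;
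\item some ideal of norm $D_0\ell$ in $F$ is not $n'$-shallow.
\end{enumerate}
By Lemma \ref{lem_sparse}, the number of primes discarded is
\[\ll N2^sL/\sqrt Y\ll N^7L/Z^{12c+2}.\]
Since $Z\geq N^{12}$, some $\ell$ remains. We take $D=D_0\ell$. The ideal $\fl\fq_1\cdots\fq_s$ has norm $D$ and class $x$, so $D\equiv7\pmod 8$. Thus $D$ is admissible, has no prime factor in $S$, and satisfies \eqref{eq_size}.

\medskip\noindent\emph{The local terms.}
By Lemma \ref{lem_real}, $\delta_\infty(D)=0$. Let $p\in S\setminus\{2,p_0\}$. If $p\le Y$, then $\delta_p(D)=0$ by Proposition \ref{prop_kill}(2) and Lemma \ref{lem_genus}. If $p>Y$, then $\delta_p(D)=0$ by \eqref{eq_notss}, or by (2) and Proposition \ref{prop_local}.

It remains to treat $p_0$. As $\varphi(\fl\fq_1\cdots\fq_s)$ is odd, this ideal has an attached pair. So $\bQ(\sqrt{-D})$ embeds in the quaternion algebra ramified at $p_0$, and $p_0$ is inert in it. In Proposition \ref{prop_local} we may sum over the ideals of norm $D$ divisible by $\fl$. These are
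\[\fa_I=\fl\prod_{i\notin I}\fq_i\prod_{i\in I}\bar\fq_i,\qquad I\subset\{1,\dots,s\},\]
and the class of $\fa_I$ in $G_{n'}$ is $[\fl]g^{s-2\#I}$. All of them are $n'$-shallow by (3). By Lemma \ref{lem_class}, $\varphi(\fa_I)$ depends only on $\#I$. Since $s$ is a power of $2$, the binomial coefficient $\binom si$ is even for $0<i<s$. Therefore
\[\delta_{p_0}(D)\equiv\varphi(\fl\fq_1\cdots\fq_s)+\varphi(\fl\bar\fq_1\cdots\bar\fq_s)\pmod 2 .\]
The first term is odd. The second ideal has class $xg^{-2s}$ in $G_n$, so the second term vanishes by \eqref{eq_miss}. Hence $\delta_{p_0}(D)=1$, which proves \eqref{eq_goal}.

\subsection*{Conclusion}
In either case, Proposition \ref{prop_rec} gives a prime $p\notin S$ that is supersingular for $j$, with $\log p\ll(1+h(j))\sqrt D(\log D)^2$. By \eqref{eq_size}, we have $\sqrt D\le\eta\exp(O(s^6))$ and $\log D\ll N$. Since $s\ll\log(k+2+\log\eta)$, this proves Theorem \ref{thm_avoid}. \qed

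\section{Applications to elliptic curves}\label{sec_app}

\begin{proof}[Proof of Theorem \ref{thm_least}]
Let $j$ be the invariant of $E$. Let $S$ consist of the primes up to $n$ and the primes dividing $6(4a_4^3+27a_6^2)$. Then $k\ll n+\log H$, and both $1+h(j)$ and $\eta$ are $O(\log H)$. The prime $p$ given by Theorem \ref{thm_avoid} exceeds $n$, and $E$ has good supersingular reduction at $p$. Taking logarithms in the bound of that theorem gives the result.
\end{proof}

\begin{remark}
A prime of multiplicative reduction is never supersingular for $j$. So when $n=1$, it is enough to let $S$ consist of the primes of additive reduction. If their number and $|j|$ are both bounded, Theorem \ref{thm_avoid} gives $\log p\ll\log H$, with a constant depending on those bounds. This is the polynomial bound mentioned in the introduction.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm_height}]
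We use two known results. By Masser and W\"ustholz \cite{MW}, there are absolute constants $c_1,\gamma$ such that the Galois representation on $E[p]$ is surjective for every prime $p>c_1\max(1,h(j))^\gamma$. By Frey \cite{Fre}, if $p\geq5$ is a prime of good supersingular reduction at which this representation is surjective, then $h(\alpha)\geq p^{-c_2}$ for every nonzero $\alpha\in\bQ(E_{\mathrm{tor}})$ that is not a root of unity, where $c_2$ is absolute.

Apply Theorem \ref{thm_least} with $n=3+\lceil c_1\max(1,h(j))^\gamma\rceil$. Then $\log(n+\log H)$ is at most an absolute constant times $\log\log H$. We obtain a prime $p$ to which both results apply, with $\log\log p$ at most an absolute constant times $(\log\log H)^6$. The theorem follows.
\end{proof}

\end{document}
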